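# Packing odd cycles beyond the square-root barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of finding many disjoint odd cycles in an undirected $n$-vertex graph. Kawarabayashi and Reed gave an $O(\sqrt n)$-approximation and showed that the natural linear program has integrality gap $\Theta(\sqrt n)$. We improve their ratio by a polynomial factor. The result holds more generally for cycles of nonzero total label in a graph labelled by an abelian group. There is an absolute constant $\varepsilon>0$ such that the following can be done in randomized polynomial time.

- We can find $\Omega(\mathrm{OPT}^{\varepsilon})$ vertex-disjoint such cycles.
- We can approximate the vertex-disjoint problem within a factor of $O(n^{1/2-\varepsilon/4})$.
- We can approximate the edge-disjoint problem within factors $O(\mathrm{OPT}^{1-\varepsilon})$ and $O(|E|^{1/2-\varepsilon/4})$.

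## 1 Introduction

Erdős and Pósa [8] proved that every graph has $k$ disjoint cycles or a set of $O(k\log k)$ vertices meeting all cycles. Odd cycles have no such duality. Take an $h\times h$ grid and, for each $i$, join the $i$-th top vertex from the left to the $i$-th bottom vertex from the right by a short path that creates an odd cycle. The resulting *Escher wall* has no two disjoint odd cycles, yet $\Omega(h)$ vertices are needed to meet them all. Reed [20] showed that such walls are the only obstruction to the duality. They also limit the usual method of approximation.

**Theorem 1.1 (Kawarabayashi and Reed [16]).** *The maximum number of vertex-disjoint odd cycles can be approximated within $O(\sqrt n)$ in polynomial time. The integrality gap of the natural linear program is $\Theta(\sqrt n)$.*

The same paper shows that the problem is fixed-parameter tractable, and that in directed graphs a square-root ratio is essentially optimal unless P = NP. It leaves open whether $\sqrt n$ can be beaten in undirected graphs. Constant ratios are known for planar graphs and fixed orientable surfaces [21]. To our knowledge, Theorem 1.1 has remained the best bound for general graphs.

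We work in a more general setting. Let $\Gamma$ be an abelian group in which sums can be computed and compared in polynomial time. A *labelling* $\gamma$ gives each edge an element of $\Gamma$ for each direction of traversal, the two elements being opposite. The label of a walk is the sum of the labels along it. A walk is *non-null* if its label is not $0$.

> **Non-null Cycle Packing**
> **Input:** A graph $G$ with a labelling $\gamma$.
> **Find:** As many pairwise vertex-disjoint non-null cycles as possible.

We write $\nu(G)$ for the optimum. Odd cycles are the case $\Gamma=\mathbb Z_2$ with all labels equal to $1$. Other cases include negative cycles in signed graphs and homologically nontrivial cycles in embedded graphs.

**Our results.** We compute the optimum up to a polynomial, in time that is polynomial however large the optimum is.

**Theorem 1.2 (Main theorem: packing or bounding).** *There are a constant $c$ and a randomized algorithm that, given a labelled graph $G$ and $k\ge2$, in expected polynomial time either*

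1. *finds $k$ disjoint non-null cycles, or*
2. *correctly states that $\nu(G)<k^c$.*

The greedy algorithm is at its worst when the optimum is close to $\sqrt n$, and Theorem 1.2 gains a polynomial factor in that range.

**Corollary 1.3 (Beating the square root).** *Let $\varepsilon=1/c$. Non-null Cycle Packing can be approximated within $O(\mathrm{OPT}^{1-\varepsilon})$ and within $O(n^{1/2-\varepsilon/4})$ in expected polynomial time. The edge-disjoint version can be approximated within $O(\mathrm{OPT}^{1-\varepsilon})$ and within $O(|E|^{1/2-\varepsilon/4})$.*

The constant $c$ inherits the exponents of the grid theorem and the graph minor structure theorem, so $\varepsilon$ is very small. We do not know whether a subpolynomial ratio is possible.

The closest earlier work is structural. Conforti et al. [6] proved an Erdős–Pósa theorem for two-sided odd cycles on surfaces. Fiorini, Joret, Weltge and Yuditsky [10] described the graphs with few disjoint odd cycles by near-embeddings in which the odd cycles are essentially one-sided. Choi et al. [2] obtained polynomial bounds for a related width parameter, with an algorithm exponential in the parameter. Our upper bounds on $\nu$ rest on the same one-sidedness phenomenon. Combining an $\mathrm{OPT}^{\varepsilon}$ guarantee with a second algorithm to pass $\sqrt n$ has a precedent in the work of Chuzhoy, Kim and Li [5] on planar disjoint paths.

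**Our techniques.** We start from the algorithmic Erdős–Pósa scheme that Marx and Wollan [18] developed for paths with a demand pattern. Let $\mathcal P$ be a family of connected subgraphs. Whenever a small separation has members of $\mathcal P$ on both sides, they recurse. Otherwise they find a *$\mathcal P$-free* set, which no small separation cuts off from any member of $\mathcal P$. A Ramsey argument then turns this connectivity into a packing, unless it finds a forbidden induced matching.

Their scheme is exponential in two places. Freeness is tested by enumerating important separators, and the bound doubles at each level of the recursion. In Section 2 we make both steps polynomial, with a wall in the role of the free set. The main tool is an approximate freeness test that partitions the graph into trees.

In Section 3 we pack cycles at a free wall. Our Ramsey step concerns non-null paths attached to the wall: many of them are non-crossing, or many are pairwise crossing. The first outcome gives a packing. The second is an Escher wall, and unlike the induced matching of [18], it cannot be excluded by hypothesis. We show that two crossing families with different labels combine into a packing. If there is no second family, then all non-null cycles outside a small set are one-sided in a surface of small genus, and this bounds $\nu$.

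**Notation.** Graphs may have parallel edges, and "disjoint" means vertex-disjoint. A *separation* is a pair $(X,Y)$ of sets with union $V(G)$ and no edge between $X\setminus Y$ and $Y\setminus X$. An *$h$-wall* is a subdivided hexagonal grid with $h$ disjoint *rows* and $h$ disjoint *columns*. Every row meets every column, and the subdivided hexagons are called *bricks*.

A labelled graph is *balanced* if it has no non-null cycle. *Shifting* at a vertex adds a fixed element to the labels of the edges leaving it, and does not change the label of any closed walk. A balanced subgraph can be shifted so that all its labels are $0$. Every non-null closed walk contains a non-null cycle.

A shortest non-null cycle $C$ can be found in polynomial time. Take a breadth-first search tree rooted on $C$. Each edge of $C$ forms with two tree paths a closed walk of length at most $|C|$, and the labels of these walks sum to the label of $C$.

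**Observation 1.4 (Diverting a path).** *Let $Q$ be a non-null path, and let $P$ be a path from a vertex $u$ to $Q$ that meets $Q$ only in its last vertex. Then one of the two paths in $P\cup Q$ from $u$ to an end of $Q$ is non-null.*

Indeed, their labels differ by the label of $Q$. We call replacing $Q$ by this path *diverting $Q$ along $P$*. The part of $Q$ that is no longer used is *discarded*.

## 2 Excluding thin cycles: a polynomial Erdős–Pósa recursion

Let $W$ be an $h$-wall in $G$, where $h$ is even. If $|S|<h$, then all rows and columns avoiding $S$ lie in one component of $G-S$, which we call the *main component*.

**Definition 2.1 (Rank, free wall).** The *rank* $r(X)$ of a vertex set $X$ is the least size of a set $S$ such that $X$ avoids the main component of $G-S$, or $h/2$ if that is smaller. The wall is *$\theta$-free* if every non-null cycle has rank greater than $\theta$.

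Rank is monotone and subadditive, and a single vertex has rank at most $1$. It can be computed, together with a set $S$, by one minimum cut computation for each row.

Theorem 1.2 is a consequence of the following two statements.

**Theorem 2.2 (Reduction to free walls).** *There is a polynomial $w=w(h)$ with the following property. Given $G$, $k$, $\theta\ge1$ and an even $h>16\theta^2$, in expected polynomial time we can find either*

1. *$k$ disjoint non-null cycles, or*
2. *a set $X$ of at most $2kw$ vertices and fewer than $k$ disjoint induced subgraphs $G_i$, each with an $h$-wall that is $\theta$-free in $G_i$, such that every non-null cycle of $G-X$ lies in some $G_i$.*

**Theorem 2.3 (Packing at a free wall).** *For every $k\ge2$ there are integers $\theta,h=k^{O(1)}$, with $h>16\theta^2$ even, such that the following holds. Given a simple labelled graph $G$ with a $\theta$-free $h$-wall, in polynomial time we can either find $k$ disjoint non-null cycles or correctly state that $\nu(G)\le\theta$.*

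*Proof (of Theorem 1.2 assuming Theorems 2.2 and 2.3).* Subdivide edges to make $G$ simple. Apply Theorem 2.2 with the values $\theta,h$ of Theorem 2.3, and then apply Theorem 2.3 to each $G_i$. If neither finds $k$ cycles, then $\nu(G)\le 2kw+k\theta=k^{O(1)}$. ∎

The rest of this section proves Theorem 2.2. We first show how to test freeness approximately, and then how to find a wall well connected to a prescribed set. The recursion alternates between these two steps.

### 2.1 Testing whether a wall is free

**Lemma 2.4 (Approximate freeness test).** *Given an $h$-wall and $1\le\theta<h/2$, in polynomial time we can either confirm that the wall is $\theta$-free or find a non-null cycle of rank at most $4\theta^2$.*

*Proof.* We first build a spanning forest $\Phi$. While the graph induced by the unused vertices has a component of rank greater than $\theta$, grow a tree in that component, one vertex at a time, until its rank is $\theta+1$. Call this tree a *core* and mark its vertices as used.

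Each leftover component has rank at most $\theta$. Take a spanning tree of it and, if it has a neighbour in a core, attach it to one core by one edge. This completes $\Phi$.

A path of $\Phi$ meets at most one core and two leftover components, so its rank is at most $3\theta+1$. Moreover, every tree of $\Phi$ contains a core or spans a component of $G$.

We claim that a cycle $D$ of rank at most $\theta$ meets at most $\theta$ trees. This is clear if one tree spans the component containing $D$. Otherwise, let $S$ be a set of at most $\theta$ vertices such that $D$ avoids the main component of $G-S$. Each tree meeting $D$ contains a core, so it also meets the main component. Hence it meets $S$, and the claim follows.

Now shift the labels of $\Phi$ to $0$ and contract its trees, keeping loops and parallel edges. Find a shortest non-null cycle in the contracted graph. If there is none with at most $\theta$ vertices, then the wall is $\theta$-free by the claim. Otherwise this cycle expands to a non-null cycle of $G$ whose vertices lie on at most $\theta$ paths of $\Phi$. Its rank is at most $\theta(3\theta+1)\le4\theta^2$. ∎

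### 2.2 Finding a wall linked to a given set

The next statement combines the algorithmic polynomial grid theorem of Chekuri and Chuzhoy [1] with the treewidth approximation of Feige, Hajiaghayi and Lee [9]. It is our only use of randomness.

**Theorem 2.5 ([1, 9]).** *There are a polynomial $w=w(h)\ge h$ and an algorithm that, given $G$ and $h$, in expected polynomial time returns an $h$-wall in $G$ or a tree decomposition whose bags have fewer than $w/3$ vertices.*

The wall returned may lie in a useless part of the graph. In that case we delete a vertex and try again. Kawarabayashi, Thomas and Wollan [17] localize the grid theorem to a tangle by a reduction in the same spirit.

**Lemma 2.6 (A wall or a sparse separation).** *Given $G$, an even $h$, and a set $Z$ of $w$ vertices, in expected polynomial time we can find either*

1. *a separation $(X,Y)$ with $|X\cap Y|<\min\{|Z\cap X|,|Z\cap Y|\}$, or*
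2. *an $h$-wall for which $r(Z)=h/2$.*

*Proof.* Apply Theorem 2.5. A tree decomposition yields a separation whose separator lies in a bag and which has at most $2w/3$ vertices of $Z$ strictly on either side. This is outcome 1. We may therefore assume that we get a wall with $q:=r(Z)<h/2$.

Extend $Z$ to a maximal set $Z'$ of rank $q$, and choose $v\notin Z'$. Then $r(Z'+v)>q$. Recurse on $G-v$. A wall satisfying outcome 2 in $G-v$ also satisfies it in $G$. It remains to convert a separation $(X,Y)$ of $G-v$ satisfying outcome 1 into one of $G$.

Choose $S$ of size $q$ such that $Z'$ avoids the main component $K$ of $G-S$. Then $v\in K$. Put $B=K\cup S$ and $O=X\cap Y\cap B$. We claim that, after possibly exchanging $X$ and $Y$,

$$|O|\ge|S\cap X|. \tag{1}$$

This is clear if $|O|\ge q$. Otherwise $|S\cup O\cup\{v\}|\le 2q<h$, so some row avoids this set. That row lies in $K$ and avoids $X\cap Y$, so we may assume that it lies in $Y\setminus X$.

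All neighbours of the set $K\cap(Y\setminus X)$ outside it belong to $S'=O\cup\{v\}\cup(S\setminus X)$. Hence the main component of $G-S'$ lies in $K\cap(Y\setminus X)$ and avoids $Z'+v$. It follows that $|S'|\ge q+1$, which gives (1).

The pair $(X\setminus K,\;Y\cup B)$ is a separation of $G$. Its separator is $((X\cap Y)\setminus B)\cup(S\cap X)$, which by (1) is no larger than $X\cap Y$. As $Z$ avoids $K$, its two sides contain $Z\cap X$ and $Z\cap Y$. Thus it satisfies outcome 1. ∎

### 2.3 Proof of Theorem 2.2

We first give a procedure that, for one unbalanced graph $G$, returns one of the following:

- (a) a set of at most $w$ vertices meeting all non-null cycles;
- (b) a separation $(X,Y)$ with $|X\cap Y|\le w$ such that $G[X]$ and $G[Y\setminus X]$ are both unbalanced;
- (c) a $\theta$-free $h$-wall.

The procedure maintains a partition $(I,Z,R)$ of $V(G)$ such that $G[I]$ is balanced, $|Z|\le w$, and no edge joins $I$ to $R$. Initially $R=V(G)$.

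In each round, move vertices from $R$ to $Z$ until $|Z|=w$ or $R=\emptyset$. If $G[R]$ is balanced, return $Z$ as in (a). Otherwise apply Lemma 2.6 to $Z$. We will either finish or find a separation $(X,Y)$ such that

$$|X\cap Y|<|Z\cap Y|\quad\text{and}\quad G[Y\setminus X]\text{ is balanced.}\tag{2}$$

Suppose the lemma returns a separation. If both of its strict sides are unbalanced, we have (b). Otherwise (2) holds after a possible exchange of the sides.

Suppose the lemma returns a wall, and apply Lemma 2.4. If the wall is confirmed to be $\theta$-free, we have (c). Otherwise we get a non-null cycle $D$ and a set $S$ with $|S|\le4\theta^2$ such that $D$ avoids the main component $K$ of $G-S$. Put $X=V(G)\setminus K$ and $Y=K\cup S$. Since $r(Z\setminus K)\le|S|$, subadditivity gives

$$|Z\cap Y|\ge|Z\cap K|\ge h/2-|S|>|S|=|X\cap Y|.$$

The graph $G[X]$ contains $D$. So we have (b) if $G[K]$ is unbalanced, and (2) otherwise.

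Given (2), replace $(I,Z,R)$ by

$$\bigl((Y\setminus X)\cup(I\setminus Y),\ \ (Z\setminus Y)\cup(X\cap Y),\ \ R\setminus Y\bigr).$$

No edge joins $Y\setminus X$ to a vertex outside $Y$, so the invariants are preserved. The new set $Z$ has fewer than $w$ vertices, so the next round shrinks $R$ or stops. Hence there are at most $n+1$ rounds.

To prove the theorem, we may assume that $G$ is unbalanced. Keep a family of disjoint unbalanced induced subgraphs, starting with $G$ alone, and run the procedure on each member. In outcome (b), replace the member by its subgraphs on $X$ and on $Y\setminus X$, and record $X\cap Y$. In outcome (a), record the returned set and process that member no further.

If the family ever has $k$ members, take a non-null cycle from each. Otherwise outcomes (a) and (b) each occur fewer than $k$ times. Return the union of the recorded sets, together with the members that ended in outcome (c). ∎

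## 3 Packing at a free wall: clique minors and surfaces

In this section we prove Theorem 2.3. We use two known theorems. A *$U$-path* is a path with distinct ends in $U$ and no other vertex in $U$.

**Theorem 3.1 (Non-null $U$-paths [3, 4]).** *A maximum family of disjoint non-null $U$-paths can be found in polynomial time. If it has fewer than $L$ members, then some set of at most $2L-2$ vertices meets every non-null $U$-path.*

Such a set also meets every non-null path with both ends in $U$.

The second theorem needs some definitions. A *decomposition* of a graph in a surface $\Sigma$ writes the graph as a union of edge-disjoint subgraphs $G_c$. These are indexed by closed discs $c\subseteq\Sigma$ with disjoint interiors, called *cells*. Some vertices, the *nodes*, are identified with distinct points on the boundaries of cells. The nodes of $G_c$ are those on the boundary of $c$. Distinct cells meet only in nodes, and so do their graphs.

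A cell with more than three nodes is a *vortex*. It has *depth* at most $d$ if, for every division of its nodes into two cyclic intervals, $G_c$ has at most $d$ disjoint paths between the intervals. A wall is *grounded* if it uses no edge of a vortex and each of its cycles uses edges of at least two cells.

A model of a $K_t$ minor is *controlled* by the wall $W$ if, whenever $|S|<t$, every branch set avoiding $S$ lies in the main component of $G-S$.

**Theorem 3.2 (Local structure theorem; Gorsky, Seweryn and Wiederrecht [13, Theorem 15.1], see also [19]).** *There are polynomials $p=p(t)$ and $f(t,r)$ with the following property. Given $t\ge5$, $r$, a graph $G$ and a wall $W$ of order at least $f(t,r)$, in time polynomial in $t$, $r$ and $|V(G)|$ we can find either*

1. *a model of $K_t$ controlled by $W$, or*
2. *a set $A$ of at most $p$ vertices, a decomposition of $G-A$ in a surface of Euler genus at most $p$ with at most $p$ vortices, each of depth at most $p$, and a grounded $r$-subwall $W'$ of $W$.*

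We now fix the parameters. Let $t=39k^2$ and $p=p(t)$. Let $\beta$ be the number given by Lemma 3.5 below, which is polynomial in $p$ and depends on nothing else. Put

$$\kappa=k+\beta,\qquad L_2=3\kappa^4,\qquad n_1=2L_2+k(6k+1),\qquad L_1=\kappa^3n_1,$$
$$\theta=p+2L_1,\qquad m=\theta+1,\qquad r=400(p+1)(k+p)m.$$

Let $h$ be the least even integer larger than both $16\theta^2$ and $f(t,r)$. All these numbers are $k^{O(1)}$.

**Lemma 3.3 (Packing from a clique minor).** *If $W$ is $\theta$-free and outcome 1 of Theorem 3.2 is given, then in polynomial time we can find $k$ disjoint non-null cycles or conclude that $\nu(G)\le6k$.*

**Lemma 3.4 (Packing from a surface).** *If $W$ is $\theta$-free and outcome 2 of Theorem 3.2 is given, then in polynomial time we can find $k$ disjoint non-null cycles or conclude that $\nu(G)\le\theta$.*

Theorem 2.3 follows at once from these two lemmas and Theorem 3.2. We prove Lemma 3.3 in Section 3.1 and Lemma 3.4 in Sections 3.2–3.4.

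### 3.1 Handling clique minors

The argument adapts the treatment of odd clique minors by Geelen, Gerards, Reed, Seymour and Vetta [11]. We give it in full because we need arbitrary labels and a running time polynomial in $k$.

*Proof (of Lemma 3.3).* Represent the model by disjoint trees, with one *connecting edge* for each pair of trees. Let $L=3k$, and split the model into $k$ disjoint submodels with $13L$ trees each. If all of them are unbalanced, we are done. Otherwise let $M$ be a balanced submodel, and shift its labels to $0$.

In each tree $T$ of $M$, choose a *centre* $x_T$ such that every component of $T-x_T$ is incident with at most half of the $13L-1$ connecting edges of $M$ at $T$. Let $U$ be the set of centres, and apply Theorem 3.1.

**Few paths.** Suppose a set $Y$ with $|Y|\le2L-2$ meets all non-null $U$-paths. We claim that it meets every non-null cycle $D$.

If $|S|\le|Y|+1$, then the main component of $G-S$ meets $D$, because $W$ is $\theta$-free. It also meets $U$, because the model is controlled. By Menger's theorem there are $|Y|+2$ disjoint paths from $D$ to $U$, and two of them avoid $Y$. Together with the two arcs of $D$, they give two paths with both ends in $U$ whose labels differ by the label of $D$. One of these is non-null, so $Y$ meets $D$. Hence $\nu(G)\le 6k$.

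**Many paths.** Otherwise we have $L$ disjoint non-null paths with ends in $U$. Give weight $0$ to the tree edges of $M$, weight $1$ to its connecting edges, and weight $2$ to all other edges. Call a tree *busy* if its centre is an end of one of the paths, and *idle* otherwise. We perform the following two kinds of diversion for as long as they reduce the total weight.

First, suppose an idle tree meets a path. Divert along a shortest path in that tree from its centre to the union of the paths. The discarded part ends in another tree, so the weight drops. We may thus assume that idle trees avoid the paths.

Second, for a busy tree $T$ and an idle tree $T'$, let $Q(T,T')$ be the following path. It starts at $x_{T'}$, crosses the connecting edge into $T$, and runs towards $x_T$ until it first meets one of the paths. Diverting along it adds weight $1$. We may thus assume that the part it would discard has weight at most $1$.

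Define the *tail* of an end of a path to be its longest initial segment of weight at most $1$. Then each $Q(T,T')$ ends on a tail. A tail lies in $M$. It meets at most one tree besides its own, and meets that tree in a subpath. Every one of our paths is non-null and so has an edge of weight $2$, which separates its two tails.

For each of the $2L$ busy trees $T$ in turn, choose two idle trees $T',T''$ not chosen before. At least $7L$ are available. We can therefore arrange that their connecting edges enter different components of $T-x_T$, or that one of them ends at $x_T$.

Call $T$ *good* if $Q(T,T')$ or $Q(T,T'')$ ends on the tail of $x_T$. If $T$ is not good, these two paths are disjoint and end in different components of $T-x_T$. They then reach two different tails, neither of which starts in $T$.

Let $a$ be the number of good trees. The good trees let us reach $a$ distinct tails by disjoint paths from distinct idle trees. The other busy trees let us reach $2(2L-a)$ distinct tails in the same way. One of these two numbers is at least $4L/3=4k$. Hence both tails are reached for at least $k$ of the $3k$ paths.

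Close each such path through its two idle trees and their connecting edge. All edges added or dropped lie in $M$ and have label $0$. We obtain $k$ disjoint non-null cycles. ∎

### 3.2 Preparing the surface

Assume from now on that we have outcome 2 of Theorem 3.2, with surface $\Sigma$.

**Strips.** Cutting $W'$ into blocks gives a model of a square grid of order $r/10$ in which every branch set contains a brick. As $W'$ is grounded, every branch set contains a node.

Call the union of the branch sets in one grid row a *strip*. The strips are disjoint and connected, there are more than $\theta$ of them, and each meets more than $\theta$ columns of $W$. Consequently:

$$\text{if }|S|\le\theta,\text{ then every strip avoiding }S\text{ lies in the main component of }G-S.\tag{3}$$

**Replacing the small cells.** Let $c$ be a cell that is not a vortex, and let $S$ consist of $A$ and the nodes of $c$. By (3), the main component of $G-S$ contains a node, so it avoids $G_c$. Since $W$ is $\theta$-free, $G_c$ is balanced.

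Replace $G_c$ by a graph on its nodes. Join $x$ and $y$ if $G_c$ has an $x$–$y$ path through no other node, and give the new edge the label of that path. Draw the new edges inside $c$. Doing this for all such cells gives a graph $G_0$ embedded in $\Sigma$, whose vertices are the nodes. Let $G^*$ be the union of $G_0$ and the graphs of the vortices.

Every path of $G-A$ between vertices of $G^*$ projects to a path of $G^*$ whose vertices it contains. A non-null cycle $D$ of $G-A$ is not contained in a replaced cell. It therefore projects to a cycle $D^*$ of $G^*$ with the same label and with $V(D^*)\subseteq V(D)$.

Conversely, two disjoint cycles of $G^*$ cannot both use edges of the same replaced cell, since that cell has at most three nodes. So disjoint non-null cycles of $G^*$ lift to disjoint non-null closed walks of $G$. It thus suffices to find our cycles in $G^*$.

**One-sidedness.** Orient every cell, and orient a neighbourhood of every node. For a vertex $u$ in a cell $c$, let $o(c,u)=1$ if $u$ is a node at which the two orientations disagree, and let $o(c,u)=0$ otherwise. For an edge $uv$ of $G^*$ in the cell $c$, put

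$$\lambda(uv)=o(c,u)+o(c,v)\in\mathbb Z_2.$$

Call a cycle *one-sided* if its $\lambda$-label is $1$, and *two-sided* otherwise.

A *passage* of a cycle or path is a subpath in a vortex that joins two distinct nodes and contains no other node. Regard each vortex as a round disc and draw each passage as a straight segment. A cycle with at least two nodes then becomes a closed curve in $\Sigma$, its *trace*. The trace reverses orientation exactly when the cycle is one-sided. Cycles with fewer than two nodes lie in one vortex and are two-sided.

**A disc with ports.** Paths of $W'$ between nodes project to $G_0$. Hence the nodes in the branch sets form a model of the same grid in $G_0$. Contracting this model gives a grid drawn in $\Sigma$.

We use a theorem of Geelen, Richter and Salazar [12]: if a square grid of order at least $s(\ell+1)$ is drawn in a surface of Euler genus less than $s^2$, then some $\ell\times\ell$ subgrid is drawn in a disc bounded by its outer cycle. Apply it with $s=p+1$ and $\ell=30(k+p)m$, and undo the contractions. Inside the disc we find $k+p$ plane walls of order $10m$ in $G_0$ that bound pairwise disjoint discs. The rows of each wall lie in distinct strips.

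The interior of a vortex lies in a face of $G_0$, so it meets at most one of these discs. Thus $k$ of the discs meet the interior of no vortex. If each of them contains a non-null cycle, we are done.

Otherwise take a balanced one and remove the outermost layer of its wall. We get a closed disc $\Delta$ that contains no node of a vortex. Shift $\gamma$ and $\lambda$ so that both vanish on all edges in $\Delta$.

Let $C_0$ be the boundary of a central subwall of order $4m$, and let $\Omega\subseteq\Delta$ be the closed disc it bounds. Choose vertices $u_1,\dots,u_m$, called *ports*, from left to right where every second column leaves the top of this subwall. The wall provides the following.

- (D1) There are disjoint nested cycles $C_1,\dots,C_m$ in $\Delta\setminus\Omega$ surrounding $\Omega$. Each contains nodes of at least $m$ strips.
- (D2) There are disjoint paths $R_1,\dots,R_m$ in $\Delta$, where $R_j$ joins $u_j$ to $C_m$ and meets $\Omega$ only in $u_j$.
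- (D3) Every non-crossing matching of ports is realized by disjoint paths in $\Omega$.

For (D3), send each matched pair down its two columns and along a row. Use a deeper row for a pair than for all the pairs nested inside it.

A *chord* is a path of $G^*$ that joins two ports and is otherwise disjoint from $\Omega$. We direct it from its lower to its higher port. Two disjoint chords *cross* if their ends alternate. A chord is *two-sided* if its $\lambda$-label is $0$.

The chords are exactly the $U$-paths of the graph obtained by deleting everything in $\Omega$ except the set $U$ of ports. So Theorem 3.1 applies to chords.

### 3.3 Two upper bounds

The first bound is topological. We use two known results.

- Suppose a graph consists of a graph embedded in a surface of Euler genus at most $p$, together with at most $p$ disjoint graphs attached along the boundaries of disjoint empty discs. Suppose each attached graph has a path decomposition with bags of size at most $d$, the $i$-th bag containing the $i$-th boundary vertex. Then the largest clique minor has order $O(d\sqrt p)$ (Joret and Wood [15]).
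- An $N$-vertex graph with no $K_{\eta+1}$ minor has an independent set of size at least $N/(2\eta-1)$ (Duchet and Meyniel [7]).

**Lemma 3.5 (Topological bound).** *There is a number $\beta=O(p^{5/2})$, depending only on $p$, such that $G^*$ has at most $\beta$ disjoint one-sided cycles and at most $\beta$ disjoint, pairwise crossing, two-sided chords.*

*Proof.* Consider a family of $N$ disjoint one-sided cycles, or of $N$ disjoint chords. We first find a large subfamily in which passages of different members do not cross.

Number the nodes of a vortex as $x_1,x_2,\dots$ in cyclic order. Associate the interval $[i,j]$ with a passage between $x_i$ and $x_j$, where $i<j$. Each passage meets at most two others, so any set of passages has a pairwise disjoint subset of at least a third of its size. By the depth bound, at most $3p$ intervals contain both $i$ and $i+1$. Hence at most $3p+2$ intervals contain any given $i$.

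Form an auxiliary graph from $G_0$ as follows. In each vortex, add a new neighbour $x_i'$ of each $x_i$, drawn just inside the cell. Add one vertex for each passage, adjacent to the copies of its two ends. Finally, join two passages of the same vortex if their intervals intersect. The bags

$$\{x_i'\}\cup\{\text{passages whose interval contains }i\}$$

show that the Joret–Wood bound applies with $d=3p+3$. So the auxiliary graph has no $K_{\eta+1}$ minor, for some $\eta=O(p^{3/2})$.

The members of our family correspond to disjoint connected subgraphs of the auxiliary graph. Two of these are adjacent whenever the members have crossing passages. Contracting them and applying the Duchet–Meyniel bound gives $N'\ge N/(2\eta-1)$ members whose drawings are pairwise disjoint.

Now use the intersection form on $H_1(\Sigma;\mathbb Z_2)$. This space has dimension at most $p$, and a closed curve has self-intersection $1$ exactly when it reverses orientation.

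For one-sided cycles, the Gram matrix of the $N'$ traces is the identity, so $N'\le p$. For pairwise crossing two-sided chords, regard $\Omega$ as a round disc and close each chord by a straight segment in it. Any two of the resulting curves cross exactly once. Their Gram matrix has zeros on the diagonal and ones elsewhere, so its rank is at least $N'-1$. Thus $N'\le p+1$.

We may therefore take $\beta=(2\eta-1)(p+1)$. ∎

The second bound uses freeness. It says that a labelling with few non-null chords vanishes on almost all the cycles we want to pack.

**Lemma 3.6 (From chords to cycles).** *Let $\psi$ be a labelling of $G^*$ that vanishes on the edges in $\Delta$, and let $L\le L_1$. Suppose there are fewer than $L$ disjoint $\psi$-non-null chords. Then there is a set $Y\subseteq V(G^*)$ with $|Y|\le2L-2$ such that $\psi(D^*)=0$ for every $\gamma$-non-null cycle $D$ of $G-A-Y$.*

*Proof.* By Theorem 3.1, choose $Y$ with $|Y|\le 2L-2$ meeting all $\psi$-non-null chords. Choose a cycle $C$ from (D1) and two paths $R,R'$ from (D2) that avoid $Y$. Suppose that $D$ is a $\gamma$-non-null cycle of $G-A-Y$ with $\psi(D^*)\ne0$.

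We claim that $G^*-Y$ has two disjoint paths from $D^*$ to $C$. Otherwise some vertex $z$ meets all paths between them. Put $S=A\cup Y\cup\{z\}$, so that $|S|\le\theta$.

The main component of $G-S$ meets $D$ by freeness. It meets $V(C)$ by (D1) and (3). The graph $D-z$ is connected, avoids $S$, and contains a vertex of $D^*$. Hence $G-S$ has a path from $V(D^*)$ to $V(C)$. Its projection avoids $Y$ and $z$, a contradiction.

The two disjoint paths and the two arcs of $D^*$ give two paths with both ends on $C$, and their labels differ by $\psi(D^*)$. So $G^*-Y$ has a $\psi$-non-null $V(C)$-path $P$. As $\psi$ vanishes in $\Delta$, the path $P$ runs outside the disc bounded by $C$.

Stop $R$ and $R'$ at their first vertices on $C$. Join these two vertices to the ends of $P$ by disjoint arcs of $C$. The result is a $\psi$-non-null chord avoiding $Y$, a contradiction. ∎

### 3.4 Combining bundles

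We now label chords by the pair $(\gamma,\lambda)\in\Gamma\times\mathbb Z_2$. A *bundle of type $a$*, where $2a=0$, is a family of disjoint, pairwise crossing chords that all have label $(a,1)$.

Any pairwise crossing family can be indexed as $P_1,\dots,P_N$ so that the ends $s_i,t_i$ of the chords $P_i$ appear in the order

$$s_1<\dots<s_N<t_1<\dots<t_N.$$

**Lemma 3.7 (A packing or a bundle).** *Let $N\ge2\kappa$. Given $\kappa^3N$ disjoint chords, none with label $(0,0)$, in polynomial time we can find $k$ disjoint $\gamma$-non-null cycles or a bundle consisting of $N$ of the given chords.*

*Proof.* It suffices for the first outcome to find $\kappa=k+\beta$ disjoint cycles with labels other than $(0,0)$. By Lemma 3.5, at least $k$ of them are two-sided, and hence $\gamma$-non-null.

Regard the chords as intervals of ports. Either $\kappa$ of the intervals are disjoint, or $\kappa^2N$ of them share a point. In the latter case, by the Erdős–Szekeres theorem, either $\kappa$ are nested or $\kappa N$ are pairwise crossing. If $\kappa$ chords are disjoint or nested as intervals, close each of them through $\Omega$ using (D3), and we are done.

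Otherwise split the crossing family into $\kappa$ blocks of $N$ consecutive chords. Suppose every block has two consecutive chords $P_i,P_{i+1}$ with different labels. For one such pair in each block, join $s_i$ to $s_{i+1}$ and $t_i$ to $t_{i+1}$. This matching is non-crossing, and it gives the required $\kappa$ cycles.

So we may assume that all chords of some block have the same label $x$. Rename them $P_1,\dots,P_N$. If $2x\ne0$, join $t_i$ to $s_{2\kappa+1-i}$ for $1\le i\le2\kappa$. These pairs are nested, and we get $\kappa$ disjoint cycles of label $2x$.

Finally, suppose $2x=0$. Since $N>\beta$, Lemma 3.5 shows that the chords are not two-sided. Thus they form a bundle. ∎

**Lemma 3.8 (Two bundles give a packing).** *Let $\mathcal P$ be a bundle of type $a$ with $k(6k+1)$ chords. Let $\mathcal Q$ be a bundle of type $a'\neq a$ with $3k$ chords, disjoint from those of $\mathcal P$. Then in polynomial time we can find $k$ disjoint non-null cycles.*

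*Proof.* Split each bundle into groups of $k$ consecutive chords. Each group spans two intervals of ports, one for its lower ends and one for its upper ends. Within a bundle, all these intervals are disjoint.

The bundle $\mathcal Q$ uses $6k$ ports, so some group of $\mathcal P$ has intervals $I_1,I_2$ containing none of them. Each of $I_1,I_2$ then meets the intervals of at most one group of $\mathcal Q$. Hence some group of $\mathcal Q$ has intervals $J_1,J_2$ disjoint from both.

Of the two ways to pair $\{I_1,I_2\}$ with $\{J_1,J_2\}$, at least one is non-crossing. For each of its two pairs of intervals, join the ends of the two groups by $k$ nested arcs. Both sets of arcs join the $i$-th chord of one group to the $(k+1-i)$-th chord of the other.

By (D3) we get $k$ disjoint cycles. Since $2a=2a'=0$, each has $\gamma$-label $a-a'\ne0$. ∎

*Proof (of Lemma 3.4).* Carry out the preparation of Section 3.2, and compute a maximum family of disjoint $\gamma$-non-null chords. If it has fewer than $L_1$ members, apply Lemma 3.6 with $\psi=\gamma$. Then $A\cup Y$ meets every non-null cycle, so $\nu(G)\le p+2L_1=\theta$.

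Otherwise Lemma 3.7 gives $k$ cycles, or a bundle $\mathcal P$ of $n_1$ chords. Assume the latter, and let $a\ne0$ be its type. Define

$$\psi(e)=\gamma(e)+\lambda(e)\,a.$$

This is a labelling because $2a=0$, and it vanishes in $\Delta$. Compute a maximum family of disjoint $\psi$-non-null chords.

Suppose it has fewer than $L_2$ members, and let $Y$ be given by Lemma 3.6. Every $\gamma$-non-null cycle $D$ of $G-A-Y$ satisfies

$$0\neq\gamma(D^*)=\lambda(D^*)\,a,$$

so $D^*$ is one-sided. By Lemma 3.5, $\nu(G)\le p+2L_2+\beta\le\theta$.

We may thus assume that we have a family $\mathcal Q$ of $L_2$ disjoint $\psi$-non-null chords. We make it disjoint from most of $\mathcal P$ by a rerouting argument of the kind used by Huynh, Joos and Wollan [14].

Suppose some $P\in\mathcal P$ meets a chord of $\mathcal Q$ but shares no end with any chord of $\mathcal Q$. Follow $P$ from one end until it first meets some $Q\in\mathcal Q$. Divert $Q$ along this segment, applying Observation 1.4 to $\psi$.

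The discarded part runs from a vertex of $P$ to a port that is not on $P$. It therefore contains an edge outside $\bigcup\mathcal P$. Each diversion thus reduces the number of edges of $\mathcal Q$ outside $\bigcup\mathcal P$.

When no further diversion is possible, at most $2L_2$ chords of $\mathcal P$ meet $\mathcal Q$. Remove them from $\mathcal P$. At least $k(6k+1)$ chords remain.

No chord of $\mathcal Q$ has label $(0,0)$ or $(a,1)$, since $\psi$ vanishes on such chords. Apply Lemma 3.7 to $\mathcal Q$ with $N=3\kappa$. It gives $k$ cycles, or a bundle of type $a'\ne a$ with at least $3k$ chords. In the latter case Lemma 3.8 gives $k$ cycles. ∎

This completes the proof of Theorem 2.3, and hence of Theorem 1.2.

## 4 Approximation results: vertex-disjoint and edge-disjoint cycles

*Proof (of Corollary 1.3).* Let $K=\nu(G)\ge1$. Run the algorithm of Theorem 1.2 for $k=2,\dots,n$, and keep the largest packing found, or a single non-null cycle if none is found. This gives $\Omega(K^{\varepsilon})$ cycles, which proves the first ratio.

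Also run the greedy algorithm, which repeatedly takes a shortest non-null cycle and deletes its vertices. At least $K/2$ cycles of an optimal solution have at most $2n/K$ vertices. While one of these is untouched, the greedy cycle has at most $2n/K$ vertices, so it touches at most $2n/K$ of them. Hence the greedy algorithm finds at least $K^2/(4n)$ cycles.

The better of the two solutions has ratio

$$O\bigl(\min\{K^{1-\varepsilon},\,n/K\}\bigr)=O\bigl(n^{(1-\varepsilon)/(2-\varepsilon)}\bigr)=O\bigl(n^{1/2-\varepsilon/4}\bigr).$$

For the edge-disjoint problem, we may assume that there are no loops, since every non-null loop can be taken. Direct each edge $e$ arbitrarily. Put $\phi(e,v)=\gamma(e)$ if $v$ is its head, and $\phi(e,v)=0$ if $v$ is its tail.

Form a graph $G'$ with vertex set $E(G)$. For each vertex $v$ of $G$ and each pair of edges $e,f$ at $v$, add an edge whose label from $e$ to $f$ is $\phi(e,v)-\phi(f,v)$.

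A cycle of $G$ gives a cycle of $G'$ on its edge set, with the same label. Conversely, a cycle of $G'$ gives a closed walk of $G$ with the same label, using only edges that are vertices of that cycle. Thus edge-disjoint packings in $G$ and vertex-disjoint packings in $G'$ can be converted into each other without loss of size. Since $G'$ has $|E(G)|$ vertices, the remaining two ratios follow. ∎
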